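\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mcY}{\mathcal{Y}}
\newcommand{\Xsm}{\mathcal{X}^{\mathrm{sm}}}
\newcommand{\whts}{\widehat{s}}
\newcommand{\eps}{\epsilon}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\ls}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\title[A short proof of weak approximation]{A short proof of weak approximation for rationally connected families}
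\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short algebraic proof of the theorem of Tian and Zong on weak approximation for isotrivial families of rationally connected varieties. The proof needs no assumption on the bad fibers or on the characteristic.
\end{abstract}

\maketitle

\section{Introduction}

A variety over the function field of a curve is the generic fiber of a family, and its rational points are the sections of that family. One wants to know whether sections exist, and how freely they can be prescribed. The natural setting for both questions is rational connectedness. Fix an algebraically closed field $k$. A smooth projective $k$-variety $V$ is \emph{separably rationally connected} if it has a \emph{very free curve}, that is, a map $\PP^1\to V$ along which the tangent bundle is ample. Over $\CC$ this holds exactly when two general points lie on a rational curve. Over a field that is not algebraically closed, the term refers to the base change to an algebraic closure. The existence of sections was settled by Graber, Harris and Starr \cite{GHS} over $\CC$, and by de Jong and Starr \cite{dJS} in general.

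\begin{thm}\label{ghs}
Let $B$ be a smooth projective connected curve over $k$, and let $X$ be a smooth projective separably rationally connected variety over $K=k(B)$. Then $X(K)\neq\emptyset$.
\end{thm}

Write $K_b$ for the completion of $K$ at a closed point $b\in B$. For $k=\CC$, Hassett and Tschinkel \cite{HT} predicted the answer to the second question.

\begin{conj}\label{conj}
In the situation of Theorem \ref{ghs}, the set $X(K)$ is dense in $\prod_{i=1}^r X(K_{b_i})$ for any distinct closed points $b_1,\dots,b_r\in B$. In terms of a projective model $\mcX\to B$ of $X$: given formal sections $\whts_i$ at the $b_i$ and an integer $N\geq 1$, some section is congruent to $\whts_i$ modulo $\mathfrak m_{b_i}^N$ for all $i$.
\end{conj}

Early results covered, among other cases,
\begin{itemize}
\item conic bundles over $\PP^1$ and del Pezzo surfaces of degree at least $4$ \cite{CTG},
\item places of good reduction \cite{HT},
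\item strongly rationally simply connected varieties \cite{Has},
\item smooth cubic hypersurfaces of dimension at least $2$ \cite{Tian}.
\end{itemize}
Our point of departure is the work of Tian and Zong, who treated the following kind of bad reduction.

\begin{hyp}\label{hyp}
Over the ring of integers of some cyclic extension of $K_b$, the variety $X$ has a smooth proper model to which the Galois action extends.
\end{hyp}

\begin{thm}[{\cite[Theorem 1.6]{TZ}}]\label{tz}
Let $k=\CC$. Conjecture \ref{conj} holds whenever $b_1,\dots,b_r$ satisfy Hypothesis \ref{hyp}. In particular it holds at all places of an isotrivial family.
\end{thm}

They first use twisted stable maps to join two fixed points of a cyclic group by an equivariant rational curve. They then match the jets, either one order at a time by smoothing equivariant combs on iterated blow-ups, or by the pseudo-ideal sheaves of Roth and Starr \cite{RS}.

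The whole conjecture has recently been settled. Over $\CC$ it is contained in a theorem of Wu \cite[Theorem 1]{Wu}. That proof grafts many small spheres onto a $C^\infty$ section and solves a nonlinear $\bar\partial$-equation, following Du, Guo and Xie \cite{DGX} and Gournay \cite{Gou}. Wu also reports a preprint of Liu claiming the complex case. According to \cite[Acknowledgements]{XX}, Starr and Tian have an unpublished proof in all characteristics, based on a local--global principle for deformations. So we claim no priority for the following statement, which contains Theorem \ref{tz}. Our purpose is to give it a short proof.

\begin{thm}\label{m}
Conjecture \ref{conj} holds at all places, over every algebraically closed field $k$.
\end{thm}

One reduces at once to the single place $0$ of $B=\PP^1$. There is a multisection $T$ which has the required jet at a point $t_0$; let $z\colon T\to\PP^1$ be its projection. We keep the curve $T$ fixed and move the function $z$ in a pencil $z+\lambda h$, where $h$ has a simple zero at $t_0$. For generic $\lambda$ this function still lifts to the total space with the required jet. As $\lambda\to\infty$, a shrinking disc around $t_0$ is stretched over the whole affine line, and in the limit it gives a section. The jet may be lost in the limit, but a second deformation restores it.

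Both deformations are instances of one statement, Proposition \ref{lift}, and the bad fibers are handled there by a linear change of coordinates over the principal ideal domain $k\ps{\eps,u}[1/u]$. Apart from Theorem \ref{ghs}, which \cite{TZ} and \cite{Wu} also use, the geometric input is the classical smoothing of a comb with teeth in general fibers. We need no group actions, stacks, stable maps, resolution of singularities or analysis, and no induction on the order of the jet. The equivariant rational curves of \cite{TZ} are recovered in the Appendix.

\begin{rem}
Degenerating a multisection until a section splits off is the strategy of \cite{GHS}, and \cite{TZ} carries out a version of it with a pencil of curves. Encoding jets in the choice of a model comes from \cite{HT}, and Lemma \ref{model} is a form of N\'eron's smoothening \cite[Chapter 3]{BLR} with a parameter. Globalizing a local deformation in order to prove weak approximation is the idea of \cite{RS}.

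The closest work is that of J.~Xu and Z.~Xu \cite{XX} on very free curves in open varieties. They transport a local family of maps to $\PP^1$ by an \'etale coordinate, as we do in \S\ref{step2}, and then globalize it. Proposition \ref{lift} is a relative counterpart of their Section 3. They resolve the indeterminacy of the local family, pass to a Nash blow-up, blow up a graph along an anti-ample exceptional divisor, and apply Serre vanishing; Lemma \ref{model} replaces these four steps. We have not seen the manuscripts of Liu or of Starr and Tian, so we cannot compare our proof with theirs or exclude an overlap.
\end{rem}

\section{Preliminary results}

In this section and the next, $C$ is a smooth projective connected curve over $k$, $\Sigma\subset C(k)$ is a finite set, and $C^\circ=C\setminus\Sigma$. When a point $c\in\Sigma$ is under discussion, $u$ denotes a uniformizer at $c$.

The ring $R$ is either $k$ or $k\ps{\eps}$, and $L$ is its fraction field. We put
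\[
R\ls{u}=R\ps{u}[1/u]\subset L\ls{u}.
\]
This ring is a principal ideal domain: it is either a field or a one-dimensional localization of the factorial ring $k\ps{\eps,u}$. For a projective $k$-scheme $V$ we have $V(L\ls{u})=V(L\ps{u})$, and \emph{congruences modulo $u^N$ are always taken in this set}.

\subsection{Smoothing of combs}

We recall three standard facts.
\begin{itemize}
\item Separable rational connectedness is an open condition in smooth projective families \cite[IV.3.11]{Kol}.
\item At any point of a smooth projective separably rationally connected variety of dimension at least $3$, the tangent lines of the embedded very free curves span the tangent space \cite[II.3.14, IV.3.9]{Kol}.
\item Let $\Gamma$ be a nodal curve in a smooth variety and $\Gamma'$ a smooth component. Then $\mcN_\Gamma|_{\Gamma'}$ is the sheaf of sections of the normal bundle $\mcN_{\Gamma'}$ with at most a simple pole at each node, in the direction of the other branch. A first-order deformation smooths the node exactly when the pole occurs \cite[Lemma 2.6]{GHS}.
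\end{itemize}
The next lemma is classical \cite{KMM,GHS}. We include the proof.

\begin{lem}\label{comb}
Let $Y\to C$ be a smooth quasi-projective morphism whose general fibers are projective and separably rationally connected, and let $D\geq0$ be a divisor on $C$. If $Y\to C$ has a section, then it has a section $g$ with $H^1(C,g^*\mcT_{Y/C}(-D))=0$.
\end{lem}

\begin{proof}
It suffices to treat $Y\times\PP^3$, so assume that the fibers have dimension at least $3$. Identify $C$ with the given section. Form a comb $\Gamma$ by attaching, at distinct points $c_i\in C$, embedded very free curves $P_i$ of the fibers. By Serre duality, $H^1(C,\mcN_\Gamma|_C(-D))$ is dual to the space of homomorphisms $\mcN_C\to\omega_C(D)$ which kill the tangent line of $P_i$ at $c_i$ for all $i$. If this space is nonzero, a suitable new tooth at a general point lowers its dimension. So finitely many teeth make it zero.

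Attach two such sets of teeth, at disjoint sets of points. The vanishing then survives the removal of any one tooth, so a general section of $\mcN_\Gamma|_C$ has a pole at every $c_i$. The bundle $\mcN_\Gamma|_{P_i}$ contains the globally generated bundle $\mcN_{P_i}$ of the same rank, so $H^1(P_i,\mcN_\Gamma|_{P_i}(-c_i))=0$. Hence every section of $\mcN_\Gamma|_C$ extends to $\Gamma$, and
\[
H^1(\Gamma,\mcN_\Gamma)=H^1(\Gamma,\mcN_\Gamma(-D))=0 .
\]
The Hilbert scheme is therefore smooth at $[\Gamma]$, and a general deformation of $\Gamma$ is smooth and connected. It has degree one over $C$, so it is a section. The required vanishing follows by semicontinuity.
\end{proof}

\subsection{Change of model}

A point of $\PP^M$ over $k\ps{\eps}\ls{u}$ need not extend over $k\ps{\eps,u}$; an example is $(u:\eps)\in\PP^1$. We remove such base points by changing coordinates in the target.

\begin{lem}\label{model}
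Let $Y\subset\PP^M\times C^\circ_R$ be a closed subscheme, and let $Y^{\mathrm{sm}}$ be the smooth locus of $Y\to C^\circ_R$. For each $c\in\Sigma$ let $F_c$ be a section of $Y^{\mathrm{sm}}$ over $\Spec R\ls{u}$. Let $N\geq1$. Then $Y$ extends to a projective $C_R$-scheme $\overline Y$ with an open subscheme $\mcY$, smooth over $C_R$, such that
\begin{enumerate}
\item $\mcY$ equals $Y^{\mathrm{sm}}$ over $C^\circ_R$;
\item each $F_c$ extends to a section of $\mcY$ over $\Spec R\ps{u}$;
\item at each $c\in\Sigma$, every section of $\mcY$ over $\Spec L\ps{u}$ gives a point of $\PP^M(L\ls{u})$ congruent to $F_c$ modulo $u^N$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $c$, put $\Lambda=R\ls{u}$, and let $n$ be the relative dimension of $Y$ along $F_c$. The point $F_c$ and the embedded relative tangent space of $Y$ along $F_c$ are nested direct summands of $\Lambda^{M+1}$, of ranks $1$ and $n+1$. Since $\Lambda$ is principal, there is a basis $e_0,\dots,e_M$ of $\Lambda^{M+1}$ such that $e_0$ spans the first and $e_0,\dots,e_n$ span the second. In the affine chart $e_0+\sum_{i\geq1}x_ie_i$, the point $F_c$ is the origin, and the ideal of $Y_\Lambda$ contains polynomials
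\[
x_j-q_j(x),\qquad q_j\in(x_1,\dots,x_M)^2\Lambda[x],\qquad n<j\leq M.
\]
Substitute $x=u^mw$ and divide by $u^m$. For $m\gg0$ these polynomials become
\begin{equation}\label{eqs}
w_j-u\,r_j(w),\qquad r_j\in R\ps{u}[w],\qquad n<j\leq M.
\end{equation}

Do this at every $c\in\Sigma$. By formal gluing \cite{BL}, the trivial bundle $\OO^{M+1}$ on $C^\circ_R$ extends to a vector bundle on $C_R$ which has the basis $e_0,u^me_1,\dots,u^me_M$ over each $\Spec R\ps{u}$. Let $P\to C_R$ be its bundle of lines. Over $\Spec R\ps{u}$, the $w_i$ are coordinates on an affine chart $\Aff^M$ of $P$. Let $\overline Y$ be the schematic closure of $Y$ in $P$. Let $\mcY$ be the smooth locus of $\overline Y\to C_R$, with the hyperplane at infinity of $P|_{c\times\Spec R}$ removed for each $c\in\Sigma$. Then (1) is clear.

We check (2) after the flat base change to $\Spec R\ps{u}$, which commutes with taking the closure and the smooth locus. Let $Z\subset\Aff^M$ be defined by \eqref{eqs}. Then $\overline Y\cap\Aff^M$ is a closed subscheme of $Z$ containing the zero section, and the zero section extends $F_c$. By the Jacobian criterion, $Z$ is smooth of relative dimension $n$ along this section. At the generic point of the section $\overline Y$ is also smooth of relative dimension $n$, so $\overline Y=Z$ there. The local ring of $Z$ at the closed point of the section is regular, so it injects into its localization at the generic point of the section. Hence $\overline Y=Z$ along the whole section, which proves (2).

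A section as in (3) has the form $e_0+u^m\sum w_ie_i$ with $w_i\in L\ps{u}$. The $e_i$ do not depend on $m$, so (3) holds for $m\gg0$.
\end{proof}

\subsection{Reduction to one place}

\begin{lem}\label{one}
It suffices to prove Theorem \ref{m} for $B=\PP^1$ and $r=1$.
\end{lem}

\begin{proof}
Choose $y\in K$ with a simple zero at each $b_i$. Then $K/k(y)$ is finite and separable. The Weil restriction $X'$ of $X$ to $k(y)$ \cite[\S7.6]{BLR} is geometrically a product of conjugates of $X$, so it is smooth, projective and separably rationally connected. We have $X'(k(y))=X(K)$, and a homeomorphism
\[
X'(k\ls{y})=\prod_{y(b)=0}X(K_b).
\]
All factors are nonempty by Theorem \ref{ghs}, so the product surjects onto $\prod_iX(K_{b_i})$. Thus weak approximation for $X'$ at $y=0$ implies it for $X$ at $b_1,\dots,b_r$.
\end{proof}

\section{Finding lifts with prescribed jets}

Let $\pi\colon\mcX\to B$ be a flat projective model of $X$, and let $\Xsm$ be the smooth locus of $\pi$. In this section $R=k\ps{\eps}$ and $L=k\ls{\eps}$. We show that a deformation of a map to $B$ can be lifted to $\mcX$ over $L$ once it can be lifted on the punctured discs around $\Sigma$.

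\begin{prop}\label{lift}
Let $\varphi\colon C^\circ_R\to B$ be a morphism whose reduction $\varphi_0$ modulo $\eps$ is nonconstant. Suppose we are given
\begin{itemize}
\item a lift $f\colon C^\circ\to\Xsm$ of $\varphi_0$;
\item for each $c\in\Sigma$, a lift $F_c\colon\Spec R\ls{u}\to\Xsm$ of $\varphi$ which reduces to $f$ modulo $\eps$.
\end{itemize}
Then for every $N\geq1$ there is a morphism $\Phi\colon C_L\to\mcX$ such that $\pi\circ\Phi=\varphi$ on $C^\circ_L$ and $\Phi\equiv F_c\pmod{u^N}$ at each $c\in\Sigma$.
\end{prop}

\begin{proof}
Embed $\mcX$ in some $\PP^M$ and apply Lemma \ref{model} to $Y=\mcX\times_BC^\circ_R$. Let $\mcY_0\to C$ be the reduction of $\mcY\to C_R$ modulo $\eps$. Its general fibers are general fibers of $\pi$, hence projective and separably rationally connected. The lift $f$ extends to a section of $\overline Y$ over $C$, and this section lies in $\mcY_0$ by (1) and (2).

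Lemma \ref{comb} now gives a section $g$ of $\mcY_0$ with $H^1(C,g^*\mcT_{\mcY_0/C})=0$. The $R$-scheme of sections of $\mcY\to C_R$ is therefore smooth at $[g]$, and by Hensel's lemma $g$ extends to a section over $C_R$. Restrict this section to $C^\circ_L$, project it to $\mcX$, and extend it over $C_L$ by properness. The result is $\Phi$, and the congruences hold by (3).
\end{proof}

\section{Proof of Theorem \ref{m} using a pencil of rational functions}

By Lemma \ref{one} we may assume that $B=\PP^1$ and that one place $b$ is given.

\subsection{Set-up}

We need a family of sections, a multisection and a pencil.

\emph{The sections.} Take $s\in X(K)$, by Theorem \ref{ghs}, and spread $X$ out to a smooth projective family over a dense open subset of $B$. Lemma \ref{model}, with $R=k$ and $F_c=s$, gives a flat projective model $\pi\colon\mcX\to B$ with $s(B)\subset\Xsm$. Let $H$ be the scheme of sections $g$ of $\Xsm\to B$ with $H^1(\PP^1,g^*\mcT_{\Xsm/B}(-1))=0$. It is nonempty by Lemma \ref{comb}. For such $g$ the bundle $g^*\mcT_{\Xsm/B}$ is globally generated and has no $H^1$. So $H$ is smooth, and the evaluation map
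\[
\ev\colon H\times B\longrightarrow\Xsm
\]
is a smooth $B$-morphism. Its image $U$ is open, and $U\cap X$ is dense in $X$.

Choose a coordinate $y$ on $B$ such that $y(b)=0$ and $\pi$ is smooth over $\infty$. Fix $\whts\in\mcX(k\ps{y})=X(k\ls{y})$ and $N\geq1$. We must find a section congruent to $\whts$ modulo $y^N$.

\emph{The multisection.} Choose an \'etale map $\alpha\colon V\to\Aff^n_K$, where $V\subset X$ is a Zariski neighborhood of the image of $\whts$. On $k\ls{y}$-points, $\alpha$ is a local homeomorphism. The $K$-points outside the Zariski closure of $\alpha(V\setminus U)$ are dense in $k\ls{y}^n$. So, without changing $\whts$ modulo $y^N$, we may assume that $\alpha(\whts)$ is such a $K$-point. Then $\whts$ factors through a closed point of $U\cap X$, whose residue field is a finite extension of $k(y)$ inside $k\ls{y}$.

We thus have a smooth projective connected curve $T$, a map $f\colon T\to\mcX$ whose image meets $U$, and a point $t_0\in T$, such that the function $z=\pi\circ f$ is a uniformizer at $t_0$ and
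\[
f=\whts(z)\quad\text{on }\Spec\widehat\OO_{T,t_0}=\Spec k\ps{z}.
\]
In particular $dz\neq0$.

\emph{The pencil.} Let $\Sigma_0$ be the finite set $\{t_0\}\cup f^{-1}(\mcX\setminus\Xsm)$. The function $z$ has no pole on $\Sigma_0$. Choose a closed point $p\in f^{-1}(U)\setminus\Sigma_0$. Since $T\setminus\{p\}$ is affine, it has a regular function $h$ with
\[
\ord_c h=2\ord_c(dz)+1\qquad\text{for all }c\in\Sigma_0 .
\]
In particular $h$ has a simple zero at $t_0$. The pencil is $z+\lambda h$.

\subsection{Step 1: Deforming away from $\lambda=0$}

Take $R=k\ps{\lambda}$, $C=T$ and $\Sigma=\Sigma_0\cup\{p\}$. The additive group acts on $\PP^1$ by translations, so $\varphi=z+\lambda h$ is a morphism $(T\setminus\{p\})_R\to\PP^1$. Its reduction modulo $\lambda$ is lifted by $f$. We write down the local lifts required by Proposition \ref{lift}.

At $p$ we move along sections. As $\ev$ is smooth and $f(p)\in U$, the germ of $f$ at $p$ can be written $f(u)=\ev(\sigma(u),z(u))$ with $\sigma\in H(k\ps{u})$. Put $F_p=\ev(\sigma(u),\varphi)$. This lifts $\varphi$, lands in $\Xsm$, and reduces to $f$.

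At $c\in\Sigma_0$ we reparametrize $f$. With $z'=dz/du$, write $h=u(z')^2a$ with $a\in k\ps{u}$, and
\[
z(u+v)=z(u)+z'v+v^2Q(u,v),\qquad Q\in k\ps{u,v}.
\]
By $u$-adic iteration, the equation $\xi=\lambda a-u\xi^2Q(u,uz'\xi)$ has a solution $\xi\in\lambda R\ps{u}$. Then $\tilde u=u(1+z'\xi)$ satisfies
\[
z(\tilde u)=z+u(z')^2\bigl(\xi+u\xi^2Q(u,uz'\xi)\bigr)=z+\lambda h .
\]
So $F_c=f(\tilde u)$ lifts $\varphi$ and reduces to $f$. Since $\tilde u$ is invertible in $R\ls{u}$, the map $F_c$ factors through the generic point of $T$, and so lands in $X\subset\Xsm$. At $t_0$ it is $\whts(z+\lambda h)$.

Proposition \ref{lift} now gives, over $L=k\ls{\lambda}$, a morphism $\Phi\colon T_L\to\mcX$ with
\begin{equation}\label{star}
\pi\circ\Phi=z+\lambda h,\qquad \Phi\equiv\whts(z+\lambda h)\pmod{z^N}\ \text{ at }t_0 .
\end{equation}

\subsection{Step 2: Degenerating to $\lambda=\infty$}\label{step2}

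The conditions \eqref{star} are defined over $k(\lambda)$. They cut out a closed subscheme of $\Hom(T,\mcX)_{k(\lambda)}$, which is locally of finite type and, by Step 1, nonempty. So it has a point over a finite extension of $k(\lambda)$. Complete this extension at a pole of $\lambda$. We obtain a morphism $\Phi\colon T_L\to\mcX$ satisfying \eqref{star}, where from now on
\[
R=k\ps{\eps},\qquad L=k\ls{\eps},\qquad \mu:=1/\lambda\in\eps R .
\]

We invert the function $z+\lambda h$ near $t_0$. Expand $h$ as a power series in $z$. The equation $z+\lambda h(z)=y$ reads $h(z)+\mu z=\mu y$. The series $h(z)+\mu z\in R\ps{z}$ has no constant term, and its linear coefficient is a unit because the zero of $h$ is simple. So it has a compositional inverse $\psi\in zR\ps{z}$. Put
\[
A=k[y]\ps{\eps},\qquad \theta=\psi(\mu y)\in\eps yA .
\]
The series for $\theta$ converges $\eps$-adically because $\mu\in\eps R$, and $\theta+\lambda h(\theta)=y$. The essential point is that the coefficient of each power of $\eps$ is a \emph{polynomial} in $y$.

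The substitution $z\mapsto\theta$ defines $\Spec A\to\Spec R\ps{z}\to T_R$. Inverting $\eps$ and composing with $\Phi$, we get $F\colon\Spec A[1/\eps]\to\mcX$. Since $y$ divides $\theta$, the conditions \eqref{star} become
\begin{equation}\label{jet}
\pi\circ F=y,\qquad F\equiv\whts(y)\pmod{y^N}.
\end{equation}
In particular $F$ gives a point of the projective $K$-variety $X$ over the fraction field of $A$. We extend this point over two rings containing $K=k(y)$.
\begin{itemize}
\item The ring $A_{(\eps)}$ is a discrete valuation ring with residue field $K$. So $F$ extends over it, and reduces modulo $\eps$ to a point $s_0\in X(K)$, that is, to a section of $\pi$.
\item The ring $R\ls{y}\supset A$ is a principal ideal domain. So $F$ extends to a point $F_0\in X(R\ls{y})$.
\end{itemize}
The two extensions agree over $R\ls{y}_{(\eps)}$, because $X$ is separated. Hence $F_0$ reduces to $s_0$ modulo $\eps$.

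Apply Proposition \ref{lift} once more, with $C=B$, with $\varphi$ the projection, and with $s_0$ as the lift of $\varphi_0$. Let $\Sigma$ consist of $0$ and the points over which $\pi$ is not smooth. As local lifts take $F_0$ at $0$ and the constant family $s_0$ at the other points of $\Sigma$; all of them land in $X\subset\Xsm$. We obtain a section of $\mcX_L\to B_L$ congruent modulo $y^N$ to $F_0$, and so by \eqref{jet} to $\whts$.

The $k$-scheme of sections of $\pi$ congruent to $\whts$ modulo $y^N$ is therefore nonempty. It is locally of finite type, so it has a $k$-point. This proves Theorem \ref{m}, and with it Theorem \ref{tz}. \qed

\section{Appendix: Equivariant rational curves}

The other principal result of Tian and Zong follows from Theorem \ref{m} in every characteristic. The deduction is the one they give over $\CC$ in \cite[\S2.4]{TZ}.

\begin{cor}[{\cite[Theorem 1.4]{TZ}}]
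Let $G$ be a cyclic group whose order $l$ is invertible in $k$, and let a generator act on $\PP^1$ by $w\mapsto\zeta w$, with $\zeta$ a primitive $l$-th root of unity. Suppose that $G$ acts on a smooth projective separably rationally connected $k$-variety $V$ and fixes the points $v_0$ and $v_\infty$. Then some $G$-equivariant map $\PP^1\to V$ sends $0$ to $v_0$ and $\infty$ to $v_\infty$.
\end{cor}

\begin{proof}
By Galois descent, $X=(V\times\Spec k(w))/G$ is a form of $V$ over $K=k(w^l)$. Its $K$-points are the equivariant maps $\PP^1\to V$. Its points over $K_0$ and $K_\infty$ are the equivariant formal germs of maps at $0$ and at $\infty$. The germs with value $v_0$, respectively $v_\infty$, form open sets, which are nonempty because they contain the constant germs. By Theorem \ref{m}, some $K$-point lies in both.
\end{proof}

\end{document}
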